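\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{assume}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\nnz}{\operatorname{nnz}}
\newcommand{\Step}{\operatorname{Step}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title{A wavefront proximal point algorithm and the\\ first-order complexity of linear programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The linear rates known for proximal point and primal-dual methods in linear programming (LP) are governed by an error bound constant of the KKT system. This constant depends on the right-hand side and the cost, and it is unbounded even for the constraint matrix $(1\;\;1)$. We show that this dependence can be removed. We propose a wavefront proximal point algorithm (WPPA), which runs proximal steps for a range of primal weights and centers each step at the primal output of one neighbor and the dual output of another. For an LP in standard form, WPPA reaches relative backward error $\epsilon$ in $O(\norm{A}\chi\ln(1/\epsilon))$ passes over the matrix $A$, each applied to $O(\ln(1/\epsilon))$ vectors. Here $\chi$ is the largest norm of the inverse of a basis, and it need not be known. The bound involves neither the dimensions, nor the right-hand side, nor the cost, and the number of passes is optimal among deterministic methods. It also holds with a local constant that involves only nearly optimal bases. The same rate is obtained for every separable convex objective, without smoothness, strong convexity or any error bound.

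\medskip\noindent\textbf{Keywords:} proximal point algorithm $\cdot$ Hoffman constant $\cdot$ primal weight $\cdot$ iteration complexity $\cdot$ linear programming $\cdot$ separable convex optimization
\end{abstract}

\section{Introduction}

\subsection{Problem and motivation}

Let $T$ be a maximal monotone operator on a product $\mathcal X\times\mathcal Y$ of finite dimensional Hilbert spaces. We write $z=(x,y)$ for points and $w=(v,u)$ for residuals, and call $(z,w)$ a \emph{graph pair} if $w\in T(z)$. We study the inclusion $0\in T(z)$, whose solution set $\Omega$ is assumed nonempty. The guiding example is the LP problem
\begin{equation}\label{eq:LP}
\min_{x\in\bR^n} c^\top x\quad\text{s.t.}\quad Ax=b,\ x\ge0,
\end{equation}
where $A\in\bR^{m\times n}$ has full row rank, with the operator
\begin{equation}\label{eq:TLP}
T(x,y)=\big(c+A^\top y+N_{\bR^n_+}(x),\ b-Ax\big).
\end{equation}
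In this case $(z,w)$ is a graph pair exactly when $(x,-y)$ is a primal-dual optimal solution of the LP with data $(A,b-u,c-v)$.

The linear convergence of the proximal point algorithm (PPA)~\cite{Rock} and of its descendants is usually derived from bounded metric subregularity:
\begin{equation}\label{eq:subreg}
\dist(z,\Omega)\le\kappa_r\dist(0,T(z))\qquad\text{whenever }\norm z\le r.
\end{equation}
Lu and Qu~\cite{LQ} showed how to adapt to an unknown $\kappa_r$, and obtained an LP solver whose cost is linear in $\kappa_r$ up to logarithms. The restarted primal-dual hybrid gradient method (PDHG) has a bound of the same type~\cite{AHLL}.

The weakness of these results lies in the constant itself. For $\tau\in(0,1/2]$, consider
\begin{equation}\label{eq:example}
\min\ x_1+(1+\tau)x_2\quad\text{s.t.}\quad x_1+x_2=1,\ x\ge0 .
\end{equation}
The point $x=(0,1)$, $y=-1-\tau$ has a residual of norm $\tau$ and lies at distance more than $1$ from $\Omega$. Thus $\kappa_r\ge1/\tau$ for $r\ge3$, although the matrix is perfectly conditioned. Near ties of this kind are a recognized cause of slow progress in first-order LP solvers~\cite{LYgeo,XF}.

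The known lower bounds do not explain this behavior. They come from square linear systems, where the only obstacle is $\norm A\norm{A^{-1}}$. The counterpart of $\norm{A^{-1}}$ for~\eqref{eq:LP} is
\begin{equation}\label{eq:chi}
\chi(A):=\max\{\norm{A_B^{-1}}: B\text{ is a basis of }A\},
\end{equation}
a Hoffman-type constant of $A$ alone. We ask whether a first-order method can solve every LP at the rate at which it solves linear equations with condition number $\norm A\chi(A)$. We show that it can. The proof replaces~\eqref{eq:subreg} with the following condition.

\begin{assume}[Cross condition]\label{ass:cross}
There are $\kappa,\eta>0$ with the following properties.
\begin{enumerate}
\item[(a)] Some $(x^*,y^*)\in\Omega$ satisfies $\norm{x^*},\norm{y^*}\le\kappa\eta$.
\item[(b)] For all $\alpha,\beta\in(0,\eta]$ and all graph pairs $(z,w)$, $(z',w')$ with $\norm u,\norm{u'}\le\alpha$ and $\norm v,\norm{v'}\le\beta$,
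\begin{equation}\label{eq:cross}
\ip{x-x'}{v-v'}\ge-\kappa\alpha\beta,\qquad \ip{y-y'}{u-u'}\ge-\kappa\alpha\beta .
\end{equation}
\end{enumerate}
\end{assume}

Monotonicity says that the sum of the two inner products in~\eqref{eq:cross} is nonnegative. The cross condition asks that each of them be nonnegative up to a product of the two residual sizes. It does not require a point with a small residual to be close to $\Omega$.

\subsection{Contribution}

A \emph{pass of width $d$} is one multiplication of $A$ or $A^\top$ by a block of at most $d$ vectors. It reads the matrix once and amounts to at most $d$ matrix-vector products.

We propose the \emph{wavefront PPA} (WPPA, Algorithm~\ref{alg}) and prove that it drives the residual to zero at a linear rate under Assumption~\ref{ass:cross}, without knowing $\kappa$ or $\eta$ (Theorem~\ref{thm:WPPA}). When the solution is unique, the cross condition is weaker than~\eqref{eq:subreg} (Lemma~\ref{lem:subreg}).

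For problem~\eqref{eq:LP}, WPPA returns an exact primal-dual solution of an LP in which $b$ and $c$ have relative errors at most $\epsilon$, after
\begin{equation}\label{eq:main}
O\Big(\norm A\,\chi(A)\,\ln\frac1\epsilon\Big)\ \text{ passes of width }\ O\Big(\ln\frac1\epsilon\Big)
\end{equation}
(Theorem~\ref{thm:LP}). The hidden constants are absolute. The method consists of PDHG iterations and stores $O(\ln(1/\epsilon))$ vectors. For $\epsilon\le1/\chi$, no deterministic method needs fewer passes in order of magnitude, whatever their width (Theorem~\ref{thm:lower}). The total number of matrix-vector products is therefore optimal up to one factor $\ln(1/\epsilon)$.

The maximum in~\eqref{eq:chi} can be very large, but WPPA does not always pay for it. For $\norm b,\norm c\le1$, Theorem~\ref{thm:LP} allows $\chi(A)$ to be replaced by
\begin{equation}\label{eq:kstar}
\kappa_*:=\inf_{\epsilon\le\eta\le1}\max\{\chi_\eta,\ R/\eta\}\ \le\ \chi(A).
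\end{equation}
Here $R:=\min_{\Omega}\max\{\norm{x^*},\norm{y^*}\}$, and $\chi_\eta$ is the maximum in~\eqref{eq:chi} over those bases that are optimal for some $\eta$-perturbation of $(b,c)$. Near ties are thus harmless when the competing bases are well conditioned.

Linearity of the objective is not needed. The rate~\eqref{eq:main} holds for minimizing any separable convex function subject to $Ax=b$, with the size of a solution entering only the logarithms. An analogous bound holds for $\min g(x)+h(Ax)$ with $g$ and $h$ separable (Theorem~\ref{thm:sep}). With a randomized inner solver, $\norm A$ can be replaced by the largest column norm (Corollary~\ref{cor:rand}).

\subsection{Related work}

\begin{enumerate}
\item The bounds in~\cite{LQ,AHLL,LYhalpern} are linear in an error bound constant that depends on $(A,b,c)$. The finer analyses of PDHG in~\cite{LYgeo,Xiong,XF} separate an identification phase from a local phase, or use the geometry of level sets. They still deteriorate when the problem is nearly degenerate. For totally unimodular matrices, Hinder's bound~\cite{Hinder} is linear in the largest entry of the integer vectors $b$ and $c$.

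\item Complexity bounds that depend only on $A$ go back to Tardos~\cite{Tardos} and Vavasis and Ye~\cite{VY}, whose methods solve linear systems. The closest earlier result is due to Cole, Hertrich, Tao and V\'egh~\cite{CHTV}. They combined a fast gradient method with variable fixing, and gave a first-order LP algorithm with only logarithmic dependence on $b$ and $c$. Its bound is cubic in the circuit imbalance and contains powers of both dimensions. Ours is linear in the condition number and dimension-free; see Section~\ref{sec:compare}.

\item We verify the cross condition with classical sensitivity tools. These are the Lipschitz dependence of LP solutions on the right-hand side~\cite{MS}, and Dikin's representation of weighted least squares solutions~\cite{Dikin,BT}. Hochbaum and Shanthikumar~\cite{HS} showed that proximity results of this kind extend to separable convex objectives.

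\item Treating the primal and dual scales separately is familiar from scaling algorithms for network flows~\cite{GT}, from iterative refinement~\cite{GSW}, and from the heuristic primal weight update of PDLP~\cite{PDLP}. Renegar and Grimmer~\cite{RG} run copies of a first-order method with geometrically spaced targets and let neighbors exchange iterates. The two-dimensional scheme used here, which takes the two blocks of a proximal center from different neighbors, appears to be new.

\item Lower bounds of order $\norm A\norm{A^{-1}}\ln(1/\epsilon)$ for linear systems are due to Nemirovski~\cite{Nem}, and for randomized algorithms to Derezi\'nski, Epperly and Meyer~\cite{DEM}; see also~\cite{Shamir}. Theorem~\ref{thm:lower} is the classical adversary argument, written for passes of arbitrary width.
\end{enumerate}

\subsection{Contents and notations}

Section~\ref{sec:step} analyzes one inexact proximal step, and Section~\ref{sec:WPPA} assembles such steps into WPPA. Section~\ref{sec:convex} treats convex programs and Section~\ref{sec:LP} treats LP. Three supplementary proofs are given in the appendix.

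\textbf{Notations.} Norms are Euclidean for vectors and spectral for matrices, and $\norm z_{\cM}^2=\ip z{\cM z}$. The resolvent of an operator $T$ is $\cJ_T=(I+T)^{-1}$. We write $a_j$ for the $j$th column of $A$, $A_B$ for a submatrix of columns, and $A_{IJ}$ for the submatrix with rows $I$ and columns $J$. A function is \emph{separable} if it is a sum of functions of one coordinate each. All computations are in exact arithmetic.

\section{Inexact preconditioned proximal steps}\label{sec:step}

A step is specified by a center $\hat z=(\hat x,\hat y)$, a proximal parameter $\sigma>0$, and two targets: $\alpha>0$ for $\norm u$ and $\beta>0$ for $\norm v$. The targets determine the preconditioner
\[
\cM=\diag\Big(\frac\beta\alpha I,\ \frac\alpha\beta I\Big),
\]
so that $\beta/\alpha$ is the primal weight. The exact step is $\bar z=\cJ_{\sigma\cM^{-1}T}(\hat z)$. The \emph{error} of a graph pair $(z,w)$ is
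\begin{equation}\label{eq:error}
e=(e_x,e_y):=w+\sigma^{-1}\cM(z-\hat z),
\end{equation}
and our inexactness criterion is
\begin{equation}\label{eq:crit}
\norm{e_x}\le\beta/4,\qquad\norm{e_y}\le\alpha/4 .
\end{equation}
A graph pair is \emph{accepted} if it satisfies~\eqref{eq:crit}, $\norm u\le\alpha$ and $\norm v\le\beta$. This test is computable.

An \emph{inner solver} $\Step(\hat z,\sigma,\alpha,\beta)$ returns a graph pair after a fixed amount of work. We call it \emph{qualified} if its output satisfies~\eqref{eq:crit} whenever
\begin{equation}\label{eq:near}
\norm{\bar x-\hat x}\le\sigma\alpha,\qquad\norm{\bar y-\hat y}\le\sigma\beta .
\end{equation}

\subsection{Error bound conditions}

The following lemma, proved in the appendix, relates Assumption~\ref{ass:cross} to the usual hypothesis.

\begin{lemma}\label{lem:subreg}
Suppose that $\Omega=\{z^*\}$ and that~\eqref{eq:subreg} holds for some $r>0$ with $r\ge2\norm{z^*}$. Then Assumption~\ref{ass:cross} holds with $\kappa=6\kappa_r$ and $\eta=r/(5\kappa_r)$.
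\end{lemma}

There is no converse. By Proposition~\ref{prop:sep} below, example~\eqref{eq:example} satisfies the cross condition with $\kappa=4$ and $\eta=1$ for every $\tau$.

\subsection{Conditional success of a step}

A step meets both targets if $\hat x$ comes from a pair that is slightly too accurate in $v$, and $\hat y$ comes from a pair that is slightly too accurate in $u$. The two pairs may be far apart, and both may be far from $\Omega$.

\begin{proposition}\label{prop:step}
Let Assumption~\ref{ass:cross} hold, let $\sigma\ge40\kappa$, and let $\alpha,\beta\le\eta/4$. Suppose that there are graph pairs $(z',w')$ and $(z'',w'')$ with
\begin{align}
\norm{\hat x-x'}&\le16\kappa\alpha,& \norm{u'}&\le4\alpha,& \norm{v'}&\le\beta/2,\label{eq:refx}\\
\norm{\hat y-y''}&\le16\kappa\beta,& \norm{v''}&\le4\beta,& \norm{u''}&\le\alpha/2.\label{eq:refy}
\end{align}
Then every graph pair satisfying~\eqref{eq:crit} is accepted, and a qualified inner solver returns an accepted pair.
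\end{proposition}

\begin{proof}
Let $(z,w)$ be a graph pair whose error $e$ satisfies~\eqref{eq:crit}. Since~\eqref{eq:cross} is available only for small residuals, we use a continuation argument. Put $\tilde z=\hat z+\sigma\cM^{-1}e$, and for $s\in(0,1]$ let
\[
z_s=\cJ_{(\sigma/s)\cM^{-1}T}(\tilde z),\qquad
w_s=\frac s\sigma\cM(\tilde z-z_s)=se-\frac s\sigma\cM(z_s-\hat z).
\]
Then $(z_s,w_s)$ is a graph pair that depends continuously on $s$, and $(z_1,w_1)=(z,w)$. Firm nonexpansiveness gives $\norm{\tilde z-z_s}_{\cM}\le\norm{\tilde z-z^*}_{\cM}$ for $z^*\in\Omega$. Hence $w_s\to0$ as $s\downarrow0$, and the continuous function
\[
\varphi(s):=\max\{\norm{u_s}/\alpha,\ \norm{v_s}/\beta\}
\]
tends to $0$. We show that $\varphi(s)\le1$ implies $\varphi(s)<1$.

Assume $\varphi(s)\le1$. Let $\lambda=s\beta/(\sigma\alpha)$ and $\xi=se_x+\lambda(\hat x-x')$, so that $v_s=\xi-\lambda(x_s-x')$. Take the inner product of this identity with $2(v_s-v')$, and use
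\[
2\ip{v_s}{v_s-v'}=\norm{v_s}^2-\norm{v'}^2+\norm{v_s-v'}^2,\qquad
2\ip\xi{v_s-v'}\le\norm\xi^2+\norm{v_s-v'}^2 .
\]
We obtain
\begin{equation}\label{eq:key}
\norm{v_s}^2\le\norm{v'}^2+\norm\xi^2-2\lambda\ip{x_s-x'}{v_s-v'} .
\end{equation}
By~\eqref{eq:crit} and~\eqref{eq:refx}, $\norm\xi\le\beta/4+16\kappa\beta/\sigma\le0.65\,\beta$. The first inequality of~\eqref{eq:cross}, applied with the bounds $4\alpha$ and $\beta$, shows that the last term of~\eqref{eq:key} is at most $8\lambda\kappa\alpha\beta\le0.2\,\beta^2$. Therefore
\[
\norm{v_s}^2\le(0.25+0.4225+0.2)\,\beta^2<\beta^2 .
\]
The same computation with~\eqref{eq:refy} and the second inequality of~\eqref{eq:cross} gives $\norm{u_s}<\alpha$. Thus $\varphi$ never takes the value $1$. It follows that $\varphi(1)<1$, so $(z,w)$ is accepted.

Finally, apply this conclusion to the exact step, for which $e=0$. It gives $\frac\beta{\sigma\alpha}\norm{\bar x-\hat x}\le\beta$ and $\frac\alpha{\sigma\beta}\norm{\bar y-\hat y}\le\alpha$, which is~\eqref{eq:near}. A qualified solver therefore satisfies~\eqref{eq:crit}.
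\end{proof}

\section{Wavefront PPA (WPPA)}\label{sec:WPPA}

Fix a top scale $\eta_0>0$ and let $\delta_i=2^{-i}\eta_0$. For integers $i,j\ge0$, \emph{cell} $(i,j)$ is a step with targets $\alpha=\delta_i$ and $\beta=\delta_j$. Conditions~\eqref{eq:refx} and~\eqref{eq:refy} tell us where to find its center: $\hat x$ should come from cell $(i-2,j+1)$ and $\hat y$ from cell $(i+1,j-2)$. Both have index sum $i+j-1$. The cells with a given index sum, which we call a \emph{wavefront}, can therefore be computed simultaneously from the preceding wavefront.

\begin{algorithm}[ht]
\caption{WPPA}\label{alg}
\textbf{Input:} $0<\epsilon\le\eta_0$ and $\sigma_0>0$\\
\textbf{Initialize:} $K=\lceil\log_2(\eta_0/\epsilon)\rceil+2$ and $\sigma=\sigma_0$
\begin{algorithmic}[1]
\Loop\Comment{one stage}
\For{$t=0,\dots,2K$}
\ForAll{$i,j\ge0$ with $i+j=t$, simultaneously}
\State $\hat x=x^{i-2,j+1}$ if $i\ge2$ and that cell was accepted in this stage, and $\hat x=0$ otherwise
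\State $\hat y=y^{i+1,j-2}$ if $j\ge2$ and that cell was accepted in this stage, and $\hat y=0$ otherwise
\State $(z^{i,j},w^{i,j})=\Step(\hat z,\sigma,\delta_i,\delta_j)$; record whether this pair is accepted
\EndFor
\EndFor
\State \textbf{if} cell $(K,K)$ was accepted \textbf{then return} $(z^{K,K},w^{K,K})$
\State $\sigma=2\sigma$
\EndLoop
\end{algorithmic}
\end{algorithm}

As in~\cite{LQ}, the proximal parameter is increased when a computable test fails. Falling back to the origin after a rejected cell is what lets the method work without knowing $\eta$.

\begin{theorem}\label{thm:WPPA}
Let Assumption~\ref{ass:cross} hold with $\epsilon\le\eta\le\eta_0$, and let the inner solver be qualified. Then WPPA stops no later than the first stage with $\sigma\ge40\kappa$. The final parameter satisfies $\sigma\le\max\{\sigma_0,80\kappa\}$, and the output is a graph pair with
\[
\norm u,\norm v\le\epsilon,\qquad\norm x,\norm y\le2\sigma\eta_0 .
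\]
\end{theorem}

\begin{proof}
Let $i_0=\lceil\log_2(\eta_0/\eta)\rceil$, so that $\eta/2<\delta_{i_0}\le\eta$ and $K\ge i_0+2$. Consider a stage with $\sigma\ge40\kappa$. We prove by induction on $i+j$ that every cell with $i,j\ge i_0+2$ is accepted.

For such a cell, $\alpha=\delta_i$ and $\beta=\delta_j$ are at most $\eta/4$. If cell $(i-2,j+1)$ was accepted, its pair satisfies~\eqref{eq:refx} with $x'=\hat x$, because $\delta_{i-2}=4\alpha$ and $\delta_{j+1}=\beta/2$. If it was not accepted, the induction hypothesis forces $i-2\le i_0+1$, and hence $\eta<16\alpha$. In this case $\hat x=0$, and the pair $(z^*,0)$ from Assumption~\ref{ass:cross}(a) satisfies~\eqref{eq:refx}, since $\norm{x^*}\le\kappa\eta\le16\kappa\alpha$. The same reasoning gives~\eqref{eq:refy}. By Proposition~\ref{prop:step} the cell is accepted. In particular cell $(K,K)$ is accepted, and the algorithm stops.

In whichever stage it stops, the output is accepted, so its residuals are at most $\delta_K\le\epsilon$. By~\eqref{eq:error}, every accepted cell satisfies
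\[
\norm{x^{i,j}-\hat x}=\frac{\sigma\alpha}\beta\norm{e_x-v}\le\frac54\sigma\delta_i .
\]
Following the centers back to the origin gives $\norm x\le\frac54\sigma\eta_0(1+\frac14+\frac1{16}+\cdots)\le2\sigma\eta_0$. The bound on $\norm y$ is symmetric.
\end{proof}

\begin{remark}
One move along the table divides one target by $4$ and doubles the other. The doubling absorbs the growth in~\eqref{eq:key}, which would otherwise accumulate from cell to cell. This is why $\sigma$ can stay proportional to $\kappa$, independently of $\epsilon$.
\end{remark}

\section{Iteration complexity for convex programs}\label{sec:convex}

We now consider
\begin{equation}\label{eq:convex}
\min_{x\in\bR^n}\ g(x)+h(Ax),
\end{equation}
where $0\ne A\in\bR^{m\times n}$, and $g$ and $h$ are proper closed convex functions with computable proximal maps. The associated maximal monotone operator is
\begin{equation}\label{eq:Tl}
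T(x,y)=\big(\partial g(x)+A^\top y,\ \partial h^*(y)-Ax\big).
\end{equation}
Problem~\eqref{eq:LP} is the case where $g$ is $c^\top x$ plus the indicator of $\bR^n_+$, and $h$ is the indicator of $\{b\}$. Throughout, $L$ denotes a known upper bound on $\norm A$.

\subsection{Implementation of the step}

We apply PDHG~\cite{CP}, in its proximal point form~\cite{HY} and with Halpern anchoring as in~\cite{LYhalpern}, to the operator $T'(z):=T(z)+\sigma^{-1}\cM(z-\hat z)$. Let $\omega=\beta/\alpha$, and define $S(x,y)=(x^+,y^+)$ by
\begin{align*}
x^+&=\arg\min_{\xi}\Big\{g(\xi)+\ip{A^\top y}\xi+L\omega\norm{\xi-x}^2+\frac\omega{2\sigma}\norm{\xi-\hat x}^2\Big\},\\
y^+&=\arg\min_{\zeta}\Big\{h^*(\zeta)-\ip{A(2x^+-x)}\zeta+\frac L\omega\norm{\zeta-y}^2+\frac1{2\sigma\omega}\norm{\zeta-\hat y}^2\Big\}.
\end{align*}
The optimality conditions of these two problems read
\begin{equation}\label{eq:P}
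P(z-Sz)\in T'(Sz),\qquad P:=2L\cM-\begin{pmatrix}0&A^\top\\A&0\end{pmatrix}.
\end{equation}
Let $N=\lceil34L\sigma\rceil$. The inner solver computes
\begin{equation}\label{eq:halpern}
z_0=\hat z,\qquad z_{k+1}=\frac1{k+2}z_0+\frac{k+1}{k+2}Sz_k\quad(0\le k<N).
\end{equation}
It returns $z=Sz_N$ and $w=e-\sigma^{-1}\cM(z-\hat z)$, where $e=P(z_N-Sz_N)$.

\begin{proposition}\label{prop:inner}
This inner solver is qualified. It uses $2N+4$ products with $A$ or $A^\top$.
\end{proposition}

\begin{proof}
By~\eqref{eq:P}, the output is a graph pair with error $e$. Since $2|\ip{Ax}y|\le L\norm z_{\cM}^2$, we have $L\cM\preceq P\preceq3L\cM$. The map $S$ is the resolvent of $P^{-1}T'$. It is therefore nonexpansive in $\norm\cdot_P$, and its fixed point is $\bar z$.

Lieder~\cite{Lieder} proved that, for a nonexpansive map $S$ on a Hilbert space with a fixed point $\bar z$, iteration~\eqref{eq:halpern} satisfies $\norm{z_N-Sz_N}\le2\norm{z_0-\bar z}/(N+1)$. Under~\eqref{eq:near} we have $\norm{\hat z-\bar z}_{\cM}^2\le2\sigma^2\alpha\beta$. Hence
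\[
\frac\alpha\beta\norm{e_x}^2+\frac\beta\alpha\norm{e_y}^2=\norm e_{\cM^{-1}}^2\le3L\norm{z_N-Sz_N}_P^2\le\frac{72L^2\sigma^2\alpha\beta}{(N+1)^2}\le\frac{\alpha\beta}{16},
\]
which implies~\eqref{eq:crit}. Each of the $N+1$ evaluations of $S$ needs two products, and $e$ needs two more.
\end{proof}

\subsection{The cross condition for separable problems}

Besides $\chi(A)$, we use a constant that needs no rank assumption:
\[
\hat\chi(A):=\max\{\norm{A_{IJ}^{-1}}: A_{IJ}\text{ is a nonsingular square submatrix of }A\}.
\]

\begin{proposition}\label{prop:sep}
Let $g$ and $h$ be separable, and let $\chi=\hat\chi(A)$. Then any two graph pairs of~\eqref{eq:Tl} satisfy
\begin{equation}\label{eq:sep}
\min\{\ip{x-x'}{v-v'},\ \ip{y-y'}{u-u'}\}\ \ge\ -\chi\norm{u-u'}\norm{v-v'} .
\end{equation}
If $h$ is the indicator of a point and $A$ has full row rank, the same holds with $\chi=\chi(A)$. In both cases Assumption~\ref{ass:cross}(b) holds with $\kappa=4\chi$ for every $\eta$.
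\end{proposition}

\begin{proof}
Let $\Delta x,\Delta y,\Delta v,\Delta u$ be the differences of the two pairs. Put $p=\Delta v-A^\top\Delta y$ and $q=\Delta u+A\Delta x$. By separability, $p_j\Delta x_j\ge0$ and $q_i\Delta y_i\ge0$ for all $i$ and $j$. We derive~\eqref{eq:sep} from these sign conditions alone.

Both sides of~\eqref{eq:sep} are continuous functions of $(\Delta x,\Delta y,p,q)$. We may therefore assume that $p=D_1\Delta x$ and $q=D_2\Delta y$ with positive diagonal matrices $D_1$ and $D_2$. If $h$ is the indicator of a point, then $q=0$, and we take $D_2=0$ instead. Solving the system
\[
D_1\Delta x+A^\top\Delta y=\Delta v,\qquad -A\Delta x+D_2\Delta y=\Delta u
\]
gives $\Delta x=N_1\Delta v-C\Delta u$ and $\Delta y=C^\top\Delta v+N_2\Delta u$, where
\[
N_2=(D_2+AD_1^{-1}A^\top)^{-1},\qquad C=D_1^{-1}A^\top N_2,\qquad N_1=D_1^{-1}-D_1^{-1}A^\top N_2AD_1^{-1}.
\]
The matrices $N_1$ and $N_2$ are positive semidefinite. It thus suffices to prove $\norm C\le\chi$.

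We use Dikin's identity~\cite{Dikin,BT}, a consequence of Cramer's rule and the Cauchy--Binet formula. If $\bar A$ has full row rank and $W$ is positive diagonal, then
\[
W\bar A^\top(\bar AW\bar A^\top)^{-1}=\sum_{B}\pi_BE_B\bar A_B^{-1},\qquad \pi_B=\frac{\det(\bar A_B)^2\prod_{j\in B}W_{jj}}{\det(\bar AW\bar A^\top)} .
\]
Here $B$ ranges over the bases of $\bar A$, the matrix $E_B$ pads with zero rows, and $\sum_B\pi_B=1$.

For $D_2=0$, take $\bar A=A$ and $W=D_1^{-1}$. This gives $\norm C\le\chi(A)$. Otherwise take $\bar A=[A\ \ I]$ and $W=\diag(D_1^{-1},D_2)$. Then $C$ consists of the first $n$ rows of the left-hand side. Suppose that a basis $B$ contains the columns $J$ of $A$ and the unit vectors with indices outside $I$. The first $n$ rows of $E_B\bar A_B^{-1}$ are then $A_{IJ}^{-1}$ padded with zeros. Hence $\norm C\le\hat\chi(A)$.
\end{proof}

\subsection{Overall complexity of WPPA}

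From now on WPPA uses the inner solver~\eqref{eq:halpern} and $\sigma_0=1/L$, unless stated otherwise.

\begin{theorem}\label{thm:overall}
Let the operator~\eqref{eq:Tl} satisfy Assumption~\ref{ass:cross} with $\epsilon\le\eta\le\eta_0$. Then WPPA returns a graph pair with $\norm u,\norm v\le\epsilon$ after $O((1+L\kappa)K)$ passes of width $2K+1$, where $K=\lceil\log_2(\eta_0/\epsilon)\rceil+2$. Each pass is accompanied by $O(K)$ vector operations and proximal evaluations, and $O(K)$ vectors are stored.
\end{theorem}

\begin{proof}
A wavefront has at most $2K+1$ cells. They run the same number of inner iterations, so their products can be grouped into $2N+4=O(L\sigma)$ passes. A stage has $2K+1$ wavefronts and hence costs $O(L\sigma K)$ passes. By Theorem~\ref{thm:WPPA} and Proposition~\ref{prop:inner}, the values of $\sigma$ form a geometric sequence bounded by $\max\{1/L,80\kappa\}$. Summing over the stages proves the bound. Only two consecutive wavefronts need to be kept.
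\end{proof}

\begin{theorem}\label{thm:sep}
Let $g$ and $h$ be separable and let $\chi$ be as in Proposition~\ref{prop:sep}. Suppose that some point of $\Omega$ has $\norm{x^*},\norm{y^*}\le\chi\eta_0$. This holds, for instance, if $\eta_0\ge L\norm{z^*}$. Then, for $\epsilon\le\eta_0/2$, WPPA returns a graph pair with $\norm u,\norm v\le\epsilon$ after
\[
O\Big(L\chi\ln\frac{\eta_0}\epsilon\Big)\ \text{ passes of width }\ O\Big(\ln\frac{\eta_0}\epsilon\Big).
\]
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:sep}, Assumption~\ref{ass:cross} holds with $\kappa=4\chi$ and $\eta=\eta_0$. Apply Theorem~\ref{thm:overall} and note that $L\chi\ge1$.
\end{proof}

\begin{remark}
The functions $g$ and $h$ affect this bound only through $\ln\eta_0$. It covers the LASSO, support vector machines, $\ell_p$ regression and convex-cost network flows, with a rate that is uniform in the regularization parameter and in $p$. It also covers separable problems for which~\eqref{eq:subreg} fails, such as $\min\{x_1^4+x_2^4:x_1=x_2\}$.
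\end{remark}

The step is the subproblem of the proximal method of multipliers, so the randomized inner solvers advocated in~\cite{LQ} can also be used. The next result is proved in the appendix.

\begin{corollary}\label{cor:rand}
In the setting of Theorem~\ref{thm:sep}, let $a=\max_j\norm{a_j}$ and $p\in(0,1)$, and count a scalar proximal evaluation as one operation. Run WPPA with $\sigma_0=1/a$ and a restarted accelerated coordinate method as inner solver. With probability at least $1-p$, it stops by the first stage with $\sigma\ge160\chi$. The expected number of operations up to the end of that stage is
\[
O\Big((\nnz(A)+m+n)\;a\chi\;K^2\ln\frac{L\chi K}p\Big).
\]
\end{corollary}

\section{Application to linear programming}\label{sec:LP}

Throughout this section the LP has an optimal solution. After rescaling $x$ and $y$ we may assume that $\norm b,\norm c\le1$.

\subsection{Applicability of WPPA}

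A basis $B$ is \emph{optimal} for $(\tilde b,\tilde c)$ if $A_B^{-1}\tilde b\ge0$ and $\tilde c-A^\top A_B^{-\top}\tilde c_B\ge0$. Every LP of the form~\eqref{eq:LP} that is primal and dual feasible has an optimal basis. Define
\[
\chi_\eta:=\max\big\{\norm{A_B^{-1}}: B\text{ is optimal for some }(\tilde b,\tilde c)\text{ with }\norm{\tilde b-b}\le\eta,\ \norm{\tilde c-c}\le\eta\big\}.
\]

\begin{lemma}\label{lem:local}
For every $\eta>0$, the operator~\eqref{eq:TLP} satisfies Assumption~\ref{ass:cross}(b) with $\kappa=4\chi_\eta$.
\end{lemma}

\begin{proof}
Take two graph pairs with $\norm u,\norm{u'},\norm v,\norm{v'}\le\eta$. For $s,t\in[0,1]$ let
\[
b_s=b-u-s(u'-u),\qquad c_t=c-v-t(v'-v).
\]
By convexity, the LP with data $(b_s,c_t)$ is primal and dual feasible. Let $\Phi(s,t)$ be its optimal value, and put
\[
\Delta=\Phi(0,0)+\Phi(1,1)-\Phi(0,1)-\Phi(1,0).
\]
We have $\Phi(0,0)=c_0^\top x=-b_0^\top y$ and $\Phi(1,1)=c_1^\top x'=-b_1^\top y'$. Weak duality gives
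\[
-b_0^\top y'\le\Phi(0,1)\le c_1^\top x,\qquad -b_1^\top y\le\Phi(1,0)\le c_0^\top x'.
\]
Consequently
\begin{equation}\label{eq:mixed}
\ip{x-x'}{v-v'}\ge-\Delta,\qquad\ip{y-y'}{u-u'}\ge\Delta .
\end{equation}

It remains to bound $|\Delta|$. The set of $(s,t)$ for which a given basis $B$ is optimal is a product of two closed intervals, possibly empty. On this set, $\Phi(s,t)=(c_t)_B^\top A_B^{-1}b_s$. The endpoints of all these intervals cut $[0,1]^2$ into finitely many closed rectangles. A basis that is optimal at the center of one of them is optimal on the whole rectangle. The mixed difference of $\Phi$ over that rectangle is then its area times $(v'-v)_B^\top A_B^{-1}(u'-u)$.

These mixed differences sum to $\Delta$, and the areas sum to $1$. Hence $|\Delta|\le\chi_\eta\norm{u-u'}\norm{v-v'}$. Together with~\eqref{eq:mixed}, this proves the lemma.
\end{proof}

\subsection{Complexity results}

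\begin{theorem}\label{thm:LP}
Apply WPPA with $\eta_0=1$ and $\epsilon\le1/2$ to problem~\eqref{eq:LP}, and let $\kappa_*$ be defined by~\eqref{eq:kstar}. Then $\kappa_*\le\chi(A)$. After
\[
O\Big(L\kappa_*\ln\frac1\epsilon\Big)\ \text{ passes of width }\ O\Big(\ln\frac1\epsilon\Big),
\]
WPPA returns $(x,y)$ such that $(x,-y)$ is primal-dual optimal for an LP with data $(A,\tilde b,\tilde c)$, where $\norm{\tilde b-b}\le\epsilon$ and $\norm{\tilde c-c}\le\epsilon$. Moreover, $|c^\top x+b^\top y|=O(\kappa_*\epsilon)$.
\end{theorem}

\begin{proof}
An optimal basis of the original LP gives a point of $\Omega$ with $\norm{x^*},\norm{y^*}\le\chi(A)$. Hence $R\le\chi(A)$, and the choice $\eta=1$ shows that $\kappa_*\le\chi(A)$.

For any $\eta\in[\epsilon,1]$, Lemma~\ref{lem:local} shows that Assumption~\ref{ass:cross} holds with $\kappa=4\max\{\chi_\eta,R/\eta\}$. Also $L\kappa\ge1$. The algorithm does not depend on $\eta$, so we may apply Theorem~\ref{thm:overall} and take the infimum over $\eta$. The perturbed data are $\tilde b=b-u$ and $\tilde c=c-v$.

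Strong duality for the perturbed LP gives $c^\top x+b^\top y=v^\top x+u^\top y$. By Theorem~\ref{thm:WPPA}, this is at most $4\sigma\epsilon=O(\kappa_*\epsilon)$ in absolute value.
\end{proof}

\begin{remark}
The constant $\kappa_*$ can be far smaller than both $\chi(A)$ and $\kappa_r$. Take $A=(1\;\;1\;\;\tau)$, $b=1$ and $c=\frac13(1,1+\tau,1)$ with $\tau\le1/2$. Then $\chi(A)=1/\tau$, and $\kappa_r\ge1/\tau$ for $r\ge3$ as in~\eqref{eq:example}. The third column is not optimal for any perturbation of size at most $1/12$. Thus $\kappa_*\le12$ for all $\epsilon\le1/12$.
\end{remark}

\begin{remark}
If~\eqref{eq:subreg} holds on a ball containing the output, then $\dist(z,\Omega)\le\sqrt2\,\kappa_r\epsilon$. So even when accuracy is measured by the distance to $\Omega$, the constant $\kappa_r$ enters only the logarithms.
\end{remark}

The general form treated in~\cite{LQ} needs no transformation and no rank assumption.

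\begin{corollary}\label{cor:general}
Consider the minimization of $c^\top x$, where each row of $Ax\le b$ is imposed as an inequality or an equality, and each variable is free or nonnegative. Then the backward error guarantee of Theorem~\ref{thm:LP} is reached after $O(L\hat\chi(A)\ln(1/\epsilon))$ passes of width $O(\ln(1/\epsilon))$.
\end{corollary}

\begin{proof}
The problem has the form~\eqref{eq:convex} with separable $g$ and $h$, and the residuals $u$ and $v$ are again perturbations of $b$ and $c$. The optimal face is obtained by making some constraints tight. Its intersection with a suitable orthant therefore has a vertex $x^*$, which is either zero or given by $x^*_J=A_{IJ}^{-1}b_I$ and zeros elsewhere. Hence $\norm{x^*}\le\hat\chi(A)$. The same argument applies to the dual problem. Now use Theorem~\ref{thm:sep} with $\eta_0=1$.
\end{proof}

\subsection{A matching lower bound}

The number of passes in Theorem~\ref{thm:LP} cann be improved only by a constant factor, even if only primal feasibility is required. The proof is in the appendix.

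\begin{theorem}\label{thm:lower}
Let $\chi>1$ and $0<\epsilon\le1/\chi$. Let $d\ge1$ and $k\ge0$ be integers with
\[
k+1<\frac{\chi-1}4\ln\frac1\epsilon,
\]
and put $m=(k+2)(d+1)$ and $n=2m$. For every deterministic algorithm that accesses $A$ through $k$ passes of width $d$, there is a solvable problem~\eqref{eq:LP} with $\norm A\le\sqrt2$, $\chi(A)\le\chi$, $\norm b=1$ and $c=0$ on which its output satisfies $\norm{Ax-b}>\epsilon$.
\end{theorem}

\subsection{Comparison with related works}\label{sec:compare}

Let $\bar\kappa$ be an upper bound on the ratio of the absolute values of two nonzero entries of any circuit of $[A\ \ I]$, as in~\cite{CHTV}. Let $\norm A_1$ be the largest absolute column sum of $A$. Every entry of $A_{IJ}^{-1}$ is zero or such a ratio up to sign. Therefore
\[
\hat\chi(A)\le m\bar\kappa,\qquad \chi(A)\le\hat\chi(A),\qquad \norm A\le\sqrt n\,\norm A_1 .
\]
For totally unimodular matrices one may take $\bar\kappa=1$. Table~\ref{tab} compares the resulting bounds. Upper bounds on the variables, which are present in~\cite{CHTV}, are covered by Theorem~\ref{thm:sep}.

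\begin{table}[ht]
\centering
\small
\begin{tabular}{l|l|l}
Algorithm & Work, in matrix-vector products & Dependence on $(b,c)$\\\hline
AGPPA~\cite{LQ} & $\min\{\max_j\norm{a_j},\ \norm A_F/\sqrt m\}\,\kappa_r$ & through $\kappa_r$\\
Restarted PDHG~\cite{AHLL} & $\norm A/\text{sharpness}$ & through the sharpness\\
Restarted PDHG, totally unimodular~\cite{Hinder} & $Hm^{2.5}\sqrt{\nnz(A)}$ & linear in $H$\\
Cole et al.~\cite{CHTV} & $n^{1.5}m^2\norm A_1^2\,\bar\kappa^3$ & logarithmic\\\hline
WPPA & $\norm A\,\chi(A)\ \le\ n^{0.5}m\norm A_1\bar\kappa$ & none\\
WPPA, randomized & $\max_j\norm{a_j}\,\chi(A)\ \le\ m\norm A_1\bar\kappa$ & none\\\hline
\end{tabular}
\caption{Complexity bounds for first-order LP methods, without logarithmic factors. Here $H$ is the largest absolute entry of the integer vectors $b$ and $c$. The accuracy measures differ between the rows; for WPPA it is the relative backward error.}
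\label{tab}
\end{table}

\section{Conclusion}

We have shown that the dependence of first-order LP complexity on the right-hand side and the cost is not intrinsic. By coupling proximal steps with different primal weights, WPPA solves linear and separable convex programs in as few passes as are needed, in the worst case, for linear equations with the same condition number. For LP, only nearly optimal bases need to be well conditioned.

Some limitations remain. If single matrix-vector products are counted instead of passes, the upper and lower bounds differ by a factor $\ln(1/\epsilon)$, and we do not know which is tight. The constant $\kappa_*$ can be exponential in the input length, so the method is not polynomial on all LP problems. We assume that a solution exists. Finally, the absolute constants were not optimized, and we report no numerical experiments.

\appendix
\section{Supplementary proofs}

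\begin{proof}[\bf Proof of Lemma~\ref{lem:subreg}]
Part (a) holds because $\kappa\eta\ge r$. For part (b), we first show that $\norm{z-z^*}\le\kappa_r\norm w$ for every graph pair with $\norm w\le2\eta$.

For $s\in(0,1]$ let $z_s=\cJ_{T/s}(z+w)$ and $w_s=s(z+w-z_s)\in T(z_s)$. We use standard properties of the resolvent and the Yosida approximation~\cite[Chapter 23]{BC}: $z_s$ is continuous in $s$, $z_s\to z^*$ as $s\downarrow0$, and $\norm{w_s}$ is nondecreasing in $s$. Also $(z_1,w_1)=(z,w)$. If $\norm{z_s}\le r$, then~\eqref{eq:subreg} gives
\[
\norm{z_s}\le\norm{z^*}+2\kappa_r\eta\le0.9\,r .
\]
By continuity the path never leaves the ball of radius $r$. Thus~\eqref{eq:subreg} applies to $z$, as claimed.

Now take two pairs as in part (b). By symmetry we may assume $\beta\le\alpha$. Then $\norm{x-x'}\le2\sqrt2\,\kappa_r\alpha$ and $\norm{v-v'}\le2\beta$, so that $|\ip{x-x'}{v-v'}|\le6\kappa_r\alpha\beta$. Monotonicity gives $\ip{y-y'}{u-u'}\ge-\ip{x-x'}{v-v'}$. Both inequalities of~\eqref{eq:cross} follow.
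\end{proof}

\begin{proof}[\bf Proof of Corollary~\ref{cor:rand}]
Fix a cell, and put $\lambda=\beta/(\sigma\alpha)$ and $\mu=\alpha/(\sigma\beta)$. Let $F=f+\phi$, where
\[
f(x)=\max_y\Big\{\ip{Ax}y-h^*(y)-\frac\mu2\norm{y-\hat y}^2\Big\},\qquad\phi(x)=g(x)+\frac\lambda2\norm{x-\hat x}^2 .
\]
Let $Y(x)$ be the maximizer in the definition of $f$. Then $\nabla f=A^\top Y$ is Lipschitz with constant $L_f=L^2/\mu$, and its coordinate Lipschitz constants are at most $a^2/\mu$. The function $\phi$ is separable and $\lambda$-strongly convex. The minimizer of $F$ is $\bar x$, and we write $F^*=F(\bar x)$.

Let $\mathcal G$ be the proximal gradient map of $F$ with step $1/L_f$. It satisfies~\cite{Nesterov}
\begin{equation}\label{eq:pg}
F(\mathcal G(\hat x))-F^*\le\frac{L_f}2\norm{\hat x-\bar x}^2,\qquad\frac{L_f}2\norm{\mathcal G(\tilde x)-\tilde x}^2\le F(\tilde x)-F^* .
\end{equation}
For $x=\mathcal G(\tilde x)$, the vector $e_x=\nabla f(x)-\nabla f(\tilde x)-L_f(x-\tilde x)$ belongs to $\partial F(x)$. Hence $z=(x,Y(x))$ yields a graph pair with error $(e_x,0)$, and $\norm{e_x}^2\le8L_f(F(\tilde x)-F^*)$.

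By~\cite[Theorem 3]{FR}, $k$ iterations of the serial method APPROX started at $x_0$ give
\[
\mathbb E[F(x_k)-F^*]\le\frac{4n^2}{(k-1+2n)^2}\Big(F(x_0)-F^*+\frac{a^2}{2\mu}\norm{x_0-\bar x}^2\Big).
\]
Since $h$ is separable, each iteration costs $O(1+\nnz(A)/n)$ operations in expectation~\cite{FR}. By strong convexity and $\lambda\mu=\sigma^{-2}$, the bracket is at most $(1+a^2\sigma^2)(F(x_0)-F^*)$. Thus $k=\lceil4n\sqrt{1+a^2\sigma^2}\rceil$ iterations divide the expected gap by $4$.

The inner solver starts from $\mathcal G(\hat x)$, performs $\ell$ such runs to obtain $\tilde x$, and returns the pair described above. Under~\eqref{eq:near}, the estimates~\eqref{eq:pg} give
\[
\mathbb E\norm{e_x}^2\le4^{1-\ell}L_f^2\sigma^2\alpha^2=4^{1-\ell}(L\sigma)^4\beta^2 .
\]
Choose $\ell=\lceil\log_4(64(L\sigma)^4(2K+1)^2/p)\rceil$. By Markov's inequality, conditionally on the past, a cell satisfying~\eqref{eq:near} violates~\eqref{eq:crit} with probability at most $p/(2K+1)^2$.

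A stage has at most $(2K+1)^2$ cells. With probability at least $1-p$, the proof of Theorem~\ref{thm:WPPA} therefore applies to the first stage with $\sigma\ge40\kappa=160\chi$. Every stage has $a\sigma\ge1$ and costs $O((\nnz(A)+m+n)\,a\sigma\ell K^2)$ operations in expectation. Since $a\chi\ge1$, the values of $\sigma$ up to that stage sum to $O(\chi)$. This proves the bound.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:lower}]
Let $\gamma=(1+1/\chi)/2$ and $\varrho=(\chi-1)/(\chi+1)$. Given orthonormal vectors $q_1,\dots,q_{k+2}\in\bR^m$, define
\[
G=\gamma\Big(I-\varrho\sum_{i=1}^{k+1}q_{i+1}q_i^\top\Big),\qquad A=[G\ \ {-G}],\qquad b=q_1 .
\]
The singular values of $G$ lie in $[\gamma(1-\varrho),\gamma(1+\varrho)]=[1/\chi,1]$. Every basis of $A$ equals $G$ up to the signs and the order of its columns. Hence $\norm A\le\sqrt2$, $\chi(A)\le\chi$, and the LP is feasible. A pass with $A$ or $A^\top$ reduces to at most $d$ products with $G$ or $G^\top$.

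Fix $q_1$. After receiving the vectors of pass $t$, choose $q_{t+1}$ orthogonal to $q_1,\dots,q_t$ and to all vectors to which $G$ or $G^\top$ has been applied so far, including those of pass $t$. The later $q_i$ will be orthogonal to these vectors as well. The answers to pass $t$ therefore depend only on $q_1,\dots,q_{t+1}$. When the algorithm outputs $x=(x_+,x_-)$, choose $q_{k+2}$ in the same way, and also orthogonal to $\xi=x_+-x_-$. The dimension $m$ is large enough for all these choices.

Let $\zeta=\sum_{i=1}^{k+2}\varrho^{1-i}q_i$. Then $G^\top\zeta$ is a multiple of $q_{k+2}$, so $\ip\zeta{G\xi-b}=-1$. Since $1-\varrho^2\ge1/\chi\ge\epsilon$, we have $\norm\zeta\le\varrho^{-(k+1)}/\sqrt\epsilon$. Finally $\ln(1/\varrho)\le2/(\chi-1)$, and therefore
\[
\norm{Ax-b}\ge\sqrt\epsilon\,\varrho^{k+1}\ge\sqrt\epsilon\,\exp\Big(-\frac{2(k+1)}{\chi-1}\Big)>\epsilon.\qedhere
\]
\end{proof}

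\begin{thebibliography}{99}
\small
\bibitem{PDLP} Applegate, D., D\'iaz, M., Hinder, O., Lu, H., Lubin, M., O'Donoghue, B., Schudy, W.: Practical large-scale linear programming using primal-dual hybrid gradient. In: NeurIPS (2021)
\bibitem{AHLL} Applegate, D., Hinder, O., Lu, H., Lubin, M.: Faster first-order primal-dual methods for linear programming using restarts and sharpness. Math. Program. 201, 133--184 (2023)
\bibitem{BC} Bauschke, H.H., Combettes, P.L.: Convex Analysis and Monotone Operator Theory in Hilbert Spaces, 2nd edn. Springer (2017)
\bibitem{BT} Ben-Tal, A., Teboulle, M.: A geometric property of the least squares solution of linear equations. Linear Algebra Appl. 139, 165--170 (1990)
\bibitem{CP} Chambolle, A., Pock, T.: A first-order primal-dual algorithm for convex problems with applications to imaging. J. Math. Imaging Vis. 40, 120--145 (2011)
\bibitem{CHTV} Cole, R., Hertrich, C., Tao, Y., V\'egh, L.A.: A first order method for linear programming parameterized by circuit imbalance. In: IPCO (2024)
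\bibitem{DEM} Derezi\'nski, M., Epperly, E.N., Meyer, R.A.: The matrix-vector complexity of $Ax=b$. Preprint (2026)
\bibitem{Dikin} Dikin, I.I.: On the speed of an iterative process. Upravlyaemye Sistemy 12, 54--60 (1974)
\bibitem{FR} Fercoq, O., Richt\'arik, P.: Accelerated, parallel, and proximal coordinate descent. SIAM J. Optim. 25, 1997--2023 (2015)
\bibitem{GSW} Gleixner, A.M., Steffy, D.E., Wolter, K.: Iterative refinement for linear programming. INFORMS J. Comput. 28, 449--464 (2016)
\bibitem{GT} Goldberg, A.V., Tarjan, R.E.: Finding minimum-cost circulations by successive approximation. Math. Oper. Res. 15, 430--466 (1990)
\bibitem{HY} He, B., Yuan, X.: Convergence analysis of primal-dual algorithms for a saddle-point problem: from contraction perspective. SIAM J. Imaging Sci. 5, 119--149 (2012)
\bibitem{Hinder} Hinder, O.: Worst-case analysis of restarted primal-dual hybrid gradient on totally unimodular linear programs. Oper. Res. Lett. 57 (2024)
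\bibitem{HS} Hochbaum, D.S., Shanthikumar, J.G.: Convex separable optimization is not much harder than linear optimization. J. ACM 37, 843--862 (1990)
\bibitem{Lieder} Lieder, F.: On the convergence rate of the Halpern-iteration. Optim. Lett. 15, 405--418 (2021)
\bibitem{LYgeo} Lu, H., Yang, J.: On the geometry and refined rate of primal-dual hybrid gradient for linear programming. arXiv:2307.03664 (2023)
\bibitem{LYhalpern} Lu, H., Yang, J.: Restarted Halpern PDHG for linear programming. arXiv:2407.16144 (2024)
\bibitem{LQ} Lu, M., Qu, Z.: An adaptive proximal point algorithm framework and application to large-scale optimization. arXiv preprint (2020)
\bibitem{MS} Mangasarian, O.L., Shiau, T.-H.: Lipschitz continuity of solutions of linear inequalities, programs and complementarity problems. SIAM J. Control Optim. 25, 583--595 (1987)
\bibitem{Nem} Nemirovski, A.S.: Information-based complexity of linear operator equations. J. Complexity 8, 153--175 (1992)
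\bibitem{Nesterov} Nesterov, Y.: Gradient methods for minimizing composite functions. Math. Program. 140, 125--161 (2013)
\bibitem{RG} Renegar, J., Grimmer, B.: A simple nearly optimal restart scheme for speeding up first-order methods. Found. Comput. Math. 22, 211--256 (2022)
\bibitem{Rock} Rockafellar, R.T.: Monotone operators and the proximal point algorithm. SIAM J. Control Optim. 14, 877--898 (1976)
\bibitem{Shamir} Shamir, O.: A simple complexity lower bound for solving $Ax=b$. arXiv:2609.10874 (2026)
\bibitem{Tardos} Tardos, \'E.: A strongly polynomial algorithm to solve combinatorial linear programs. Oper. Res. 34, 250--256 (1986)
\bibitem{VY} Vavasis, S.A., Ye, Y.: A primal-dual interior point method whose running time depends only on the constraint matrix. Math. Program. 74, 79--120 (1996)
\bibitem{Xiong} Xiong, Z.: Accessible theoretical complexity of the restarted primal-dual hybrid gradient method for linear programs with unique optima. arXiv:2410.04043 (2024)
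\bibitem{XF} Xiong, Z., Freund, R.M.: Level-set geometry and the theoretical performance of PDHG for conic linear optimization. arXiv:2609.19097 (2026)
\end{thebibliography}

\end{document}
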